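\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\medskip\noindent\textbf{Proof.}}{\hfill\rule{1ex}{1ex}\par\medskip}
\newcommand{\CQFD}{\hfill$\Box$}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1.}\ }
\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\pl}{{\shortparallel}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Av}{\operatorname{Av}_t}
\newcommand{\les}{\lesssim}

\title{Oseen vortices and dipoles as asymptotic profiles for isentropic compressible flows of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

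\begin{document}
\maketitle

\begin{center}{\bf Abstract}\end{center}

We prove that, for the bidimensional isentropic compressible Navier-Stokes equations, an Oseen vortex of any circulation $\alpha$ attracts all its finite-energy perturbations. The result holds for weak solutions, with no smallness assumption and no bound on the density. For localised data the next term of the velocity is the dipole that Rodrigues~\cite{R} obtained for small smooth flows of zero circulation. When $\alpha\neq0$ the relative energy is then equivalent to an explicit multiple of $\alpha^4\,t^{-1}\ln^2t$.

\medskip
\noindent{\bf Mathematics subject classification.} 76N10, 35B40, 35Q30, 76D17.

\medskip
\noindent{\bf Keywords.} Compressible Navier-Stokes equations, weak solutions, large data, Oseen vortex, global stability, asymptotic profiles.

\section*{Introduction}

This paper deals with the long-time behaviour of a viscous isentropic fluid filling the plane. We show that, however far from equilibrium the fluid starts, it ends up with the same vortex profiles as a fluid of constant density.

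The density $\rho\geq0$, the velocity $u$ and the momentum $m=\rho u$ obey
\begin{equation}\label{CNS}
\left.\begin{array}{rcl}
\partial_t\rho+\dv m&=&0\\[1ex]
\partial_tm+\dv(\rho u\otimes u)+\nabla P(\rho)&=&Lu\ :=\ \mu\triangle u+(\mu+\lambda)\nabla\dv u
\end{array}\quad\right\}
\end{equation}
where $\mu>0$ and $\kappa=\lambda+2\mu>0$. The pressure law $P$ is $C^1$ on $[0,\infty)$, smooth with $P'>0$ on $(0,\infty)$, and comparable to $\rho^\gamma$ for large $\rho$, for some $\gamma>1$. We choose units in which the density at infinity, the sound speed at that density and $\mu$ all equal one. We also normalise $P(1)=0$.

Let us first recall the constant-density profiles. For $\alpha\in\R$ and $\beta\in\R^2$ set
\begin{gather*}
u^G(t,x)=\frac{x^\perp}{2\pi|x|^2}\big(1-e^{-|x|^2/4t}\big),\qquad U=\alpha\,u^G,\qquad u^\beta=(\beta\cdot\nabla)\,u^G,\\
\Phi(t,x)=-\frac{\alpha^2}{4\pi^2}\int_{|x|}^\infty\big(1-e^{-z^2/4t}\big)^2\,\frac{dz}{z^3}\ .
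\end{gather*}
The field $U$ is the Oseen vortex of circulation $\alpha$, $\Phi$ is its pressure, and $u^\beta$ is a dipole. One has $\dv U=0$ and
\begin{equation}\label{Oseen}
\begin{gathered}
\partial_tU=\triangle U,\qquad U\cdot\nabla U=-\nabla\Phi,\qquad U\cdot\nabla\Phi=0,\\
|\nabla^jU|\leq C_j(\sqrt t+|x|)^{-1-j},\qquad|\nabla^j\Phi|\leq C_j(\sqrt t+|x|)^{-2-j}.
\end{gathered}
\end{equation}
When $\alpha\neq0$ the vortex has infinite energy, and $(1,U)$ does not solve~\eqref{CNS}.

Gallay and Wayne~\cite{GW} proved that every constant-density flow with integrable vorticity converges to an Oseen vortex. Large perturbations of the velocity in the energy space have been studied for small circulations, mostly in exterior domains~\cite{IKL,GM,Ma}. The local stability of Oseen vortices for inhomogeneous incompressible fluids is proved in~\cite{R2}.

For compressible flows, the asymptotic profiles we know of concern small perturbations of the state of rest. Such flows were built by Kawashima~\cite{K} and described by Hoff and Zumbrun~\cite{HZ} for integrable data. Rodrigues~\cite[Theorem~1]{R} showed that the momentum behaves like $u^\beta$ in $L^p$, $p>2$, when the datum is small in $H^N$, $N\geq5$, its curl-free part is small in $L^1$, and $(1+|x|)\rot m_0$ is small in $L^1$. These assumptions force $\alpha=0$. Decay rates have since been obtained without the extra low-frequency smallness, for data that are still small in a critical norm~\cite{XX}. For large solutions, rates are known in $\R^3$ under an \emph{a priori} H\"older bound on the density~\cite{HHW}, and in bounded domains~\cite{FZZ,PS}.

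Here we remove smallness, regularity and the restriction $\alpha=0$ together. Since $U$ is singular at $t=0$, data $(\rho_0,m_0)$ are prescribed at some time $t_0\geq1$. Define
\[
a=\rho-1,\qquad w=u-U,\qquad n=m-U=\rho w+aU,\qquad X=(a,n),
\]
and $X_0=X(t_0)$. The relative energy and its dissipation are
\[
E(t)=\int_{\R^2}\e\,dx,\qquad\e=\tfrac12\rho|w|^2+\Pi(\rho),\qquad D(t)=\|\rot w\|_2^2+\kappa\|\dv w\|_2^2,
\]
where $\Pi(\rho)=\rho\int_1^\rho P(z)z^{-2}dz$. We read $\rho|w|^2$ as the convex lower semicontinuous function $|m-\rho U|^2/\rho$.

\begin{definition}\label{def}
A \emph{weak solution} on $[t_0,T]$ is a distributional solution of~\eqref{CNS} with the following properties.
\begin{enumerate}
\item $E$ is bounded, $w\in L^2(t_0,T;H^1)$, and $(\rho,m)$ is continuous in time with values in distributions.
\item $\partial_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0$ for every $b\in C^1([0,\infty))$ that is constant near infinity.
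\item For $s=t_0$ and almost every $s>t_0$, called \emph{admissible} times, and every $t\geq s$,
\begin{equation}\label{EI}
E(t)+\int_s^tD\ \leq\ E(s)+s^{-2}+\int_s^t\mathcal R,
\end{equation}
where $\mathcal R=\int_{\R^2}(\rho\nabla\Phi-a\triangle U-\rho\,w\cdot\nabla U)\cdot w\,dx$.
\end{enumerate}
It is \emph{global} if this holds for every $T$.
\end{definition}

Smooth solutions satisfy~\eqref{EI} as an equality without the term $s^{-2}$; this is the usual relative energy balance~\cite{FJN}. That term enlarges the class and simplifies the existence proof. For power laws and $\lambda+\mu\geq0$, every datum with $E(t_0)<\infty$ generates a global weak solution (Proposition~\ref{existence}).

A datum is called \emph{localised} if $\rho_0-1\in L^1$ and
\[
m_0=K_{BS}\star\omega_0+m_1,\qquad(1+|x|)\,\omega_0\in L^1,\qquad m_1\in L^1,\qquad\textstyle\int\omega_0=\alpha,
\]
where $K_{BS}(x)=x^\perp/(2\pi|x|^2)$. We then set $\beta=-\int x\,\omega_0-(\int m_1)^\perp$. The data of~\cite{HZ} and of~\cite{R} are localised.

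Let $\PP$ be the Leray projection and $\QQ=\mathbf I-\PP$. Fix a smooth radial function $0\leq\chi\leq1$, equal to one for $|\xi|\leq1$ and to zero for $|\xi|\geq2$. Let $J_\Lambda$ be the Fourier multiplier of symbol $\chi(\xi/\Lambda)$, and $J=J_1$. For $0<\sigma<1$, put
\[
g(t)=t^{-\sigma}\Big(1+t_0^\sigma E(t_0)+\sup_{1\leq s\leq t}\ s^\sigma\!\int_{s|\xi|^2\leq1}|\widehat{X_0}|^2\,d\xi\Big).
\]
Finiteness of $E(t_0)$ implies $X_0\in L^1+L^2$, so $g(t)\to0$ as $t\to\infty$.

\begin{theorem}\label{main}
Let $\alpha\in\R$, $t_0\geq1$, $0<\sigma<1$, and let $(\rho,u)$ be any global weak solution.
\begin{enumerate}
\item One has $E(t)=\mathcal O(g(t))$. In particular
\[
\lim_{t\to\infty}E(t)=0.
\]
Moreover there are $\varepsilon_0,K>0$, depending only on $P,\kappa,\alpha,\sigma$, such that $E(t_0)+t_0^{-1}\leq\varepsilon_0$ implies $\sup E\leq K(E(t_0)+t_0^{-\sigma})$.
\item If the datum is localised then, for $2<p<\infty$,
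\begin{align}
\big\|J\big(\rho-1-\Phi,\ m-U-u^\beta\big)(t)\big\|_p&=o\big(t^{-(1-\frac1p)}\big),\label{prof1}\\
\Big(\frac1t\int_t^{2t}\|(u-U-u^\beta)(s)\|_p^2\,ds\Big)^{1/2}&=o\big(t^{-(1-\frac1p)}\big).\label{prof2}
\end{align}
For $p=2$ the same holds for the divergence-free parts $J\PP(m-U-u^\beta)$ and $\PP(u-U-u^\beta)$.
\item If the datum is localised and $\alpha=0$, then $E(t)=\mathcal O(1/t)$. If it is localised and $\alpha\neq0$ then, as $t\to\infty$ through admissible times,
\begin{equation}\label{law}
E(t)\ \sim\ c_\alpha\,\frac{\ln^2t}{t}\ ,\qquad c_\alpha=\frac{\alpha^4}{2^{11}\,\pi^3\,\kappa}\ .
\end{equation}
\end{enumerate}
\end{theorem}

For smooth flows neither the cut-off nor the time average is needed. An \emph{$H^N$-solution} is a global solution such that $(a,w)$ is continuous and bounded in $H^N$ and $w\in L^2_{loc}([t_0,\infty);H^{N+1})$.

\begin{theorem}\label{smooth}
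Let $\alpha\in\R$ and let $N\geq3$ be an integer.
\begin{enumerate}
\item If $\|(a,w)(t_0)\|_{H^N}+t_0^{-1}$ is small enough, the datum generates a unique $H^N$-solution.
\item Any $H^N$-solution with localised datum, small or not, satisfies for $0\leq j\leq N-2$
\begin{align*}
\lim_{t\to\infty}t^{1-\frac1p+\frac j2}\,\big\|\nabla^j\big(\PP(m-U)-u^\beta\big)\big\|_p&=0,\qquad2\leq p\leq\infty,\\
\lim_{t\to\infty}t^{1-\frac1p+\frac j2}\,\big\|\nabla^j\big(\rho-1-\Phi,\ \QQ(m-U)\big)\big\|_p&=0,\qquad2<p\leq\infty.
\end{align*}
\end{enumerate}
\end{theorem}

\medskip\noindent{\bf Remarks:}\\[1ex]
{\bf 1.} The $L^p$ norms of $u^\beta$ and $\Phi$ are constant multiples of $t^{-(1-1/p)}$, so these are genuine profiles. The law~\eqref{law} depends on the datum only through $\alpha$. It measures the sound emitted as the depression $\Phi$ forms and spreads.\\[1ex]
{\bf 2.} The condition on $t_0$ in Theorem~\ref{smooth} asks that the Mach number of the vortex be small, the circulation being arbitrary. It is void for $\alpha=0$, by time translation. In that case Theorem~\ref{smooth} gives the dipole asymptotics of~\cite{R} with $N\geq3$ and $j\leq N-2$, instead of $N\geq5$ and $j\leq(N-5)/2$, and without smallness in $L^1$.\\[1ex]
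{\bf 3.} We do not extend the other estimates of~\cite{HZ,R}, namely the sharp $L^p$ rates for sonic waves and non-linear terms, and the range $p<2$. We claim nothing about uniqueness or regularity of large solutions.

\medskip
Parabolic rescaling turns large time into small Mach number. Sonic waves then disperse, as in~\cite{DG}, and one hopes to identify the limit by a uniqueness theorem, as in~\cite{C}. There are two obstacles. The energy method only gives $E(t)=\mathcal O(\ln t)$, so the rescaled flows need not be bounded. Moreover, nothing controls the vorticity of a weak solution in $L^1$. We overcome the first obstacle by bounding $E$ by the square of a weighted sum of past dissipation, which is bounded at many times. For the second, we show that the \emph{limit} flows have integrable vorticity, because they are generated by their own quadratic terms. The results of~\cite{GW} then apply.

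Section~1 studies linear equations, Section~2 contains the energy estimates, and Section~3 proves both theorems. We write $\widehat f(\xi)=\int f(x)e^{-\mathrm ix\cdot\xi}dx$, and $A\les B$ for $A\leq CB$. A function $f$ is called \emph{$p$-negligible} if $\|f(t)\|_p=\mathcal O(t^{-1+1/p-\eta})$ for some $\eta>0$.

\section{Linear equations}

Let $S(t)$ be the semigroup generated by $\mathcal A(a,n)=(-\dv n,\,-\nabla a+Ln)$. It acts on $\PP n$ as the heat semigroup. We write $X_\pl=(a,\QQ n)$ and $S_\pl(t)X=S(t)X_\pl$.

\subsection{Curl-free part}

On $(\widehat a,\ \xi\cdot\widehat n/|\xi|)$ the operator $\mathcal A$ acts as the matrix $\left(\begin{smallmatrix}0&-\mathrm i|\xi|\\-\mathrm i|\xi|&-\kappa|\xi|^2\end{smallmatrix}\right)$. For small $\xi$ its eigenvalues are $-\kappa|\xi|^2/2\pm\mathrm i|\xi|+\mathcal O(|\xi|^3)$, with eigenvectors $(1,\mp1)+\mathcal O(|\xi|)$. They have negative real part for every $\xi\neq0$. Hence, for bounded $\xi$ and some $c>0$,
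\begin{equation}\label{symbol}
\widehat{S_\pl}(t,\xi)=e^{-\frac\kappa2t|\xi|^2}\begin{pmatrix}\cos t|\xi|&-\mathrm i\sin t|\xi|\\-\mathrm i\sin t|\xi|&\cos t|\xi|\end{pmatrix}+\mathcal O\big(|\xi|e^{-ct|\xi|^2}\big).
\end{equation}
This is the artificial viscosity approximation of~\cite{HZ}.

\begin{proposition}\label{disp}
Let $1\leq q\leq2\leq p\leq\infty$, $j\geq0$, $0<\Lambda\leq1$. With $\Lambda_t=\min(\Lambda,t^{-1/2})$, $\nu=j+\frac2q-\frac2p$ and $d=\min(\frac1q-\frac12,\frac12-\frac1p)$,
\[
\|\nabla^jS(t)J_\Lambda\|_{L^q\to L^p}\les\Lambda_t^\nu,\qquad
\|\nabla^jS_\pl(t)J_\Lambda\|_{L^q\to L^p}\les\Lambda_t^\nu\,(1+t\Lambda_t)^{-d}.
\]
\end{proposition}

\begin{proof}
The first bound follows from $|\widehat S|\les e^{-ct|\xi|^2}$ by the Hausdorff-Young and H\"older inequalities. For the second we may assume $d>0$. Localise smoothly to a dyadic annulus $|\xi|\sim\ell\les\Lambda$. By~\eqref{symbol} and the dispersive estimate for the wave equation, the $L^1\to L^\infty$ norm of $S_\pl(t)$ there is at most
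\[
C\ell^2\big((1+t\ell)^{-1/2}+\ell\big)e^{-ct\ell^2}\les\ell^2(1+t\ell)^{-1/2}e^{-ct\ell^2/2}.
\]
Interpolation with the $L^2$ bound and Bernstein's inequality bound the dyadic piece of our operator by $C\ell^\nu(1+t\ell)^{-d}e^{-ct\ell^2/2}$. Since $\nu>d$, summing over $\ell$ gives the result.
\end{proof}

\subsection{Sound emitted by the vortex}

The vortex forces the linear system through $\nabla\Phi$. Since $(0,\nabla\Phi)=-\mathcal A(\Phi,0)$, the low-frequency response $X^O(t)=\int_{t_0}^tS(t-s)J(0,\nabla\Phi(s))\,ds$ equals
\begin{equation}\label{XO}
(J\Phi(t),0)-S_\pl(t-t_0)J(\Phi(t_0),0)-\int_{t_0}^tS_\pl(t-s)J(\partial_s\Phi,0)\,ds.
\end{equation}
It has no divergence-free part, and it vanishes if $\alpha=0$.

\begin{proposition}\label{sound}
Uniformly in $t\geq t_0\geq1$,
\begin{equation}\label{XObound}
|\widehat{X^O}(t,\xi)|\les\frac{\ln(1+|\xi|^{-2})}{1+t|\xi|^2},\qquad\|X^O(t)\|_2\les\frac{\ln2t}{\sqrt t}\ .
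\end{equation}
For fixed $t_0$, the difference $X^O-(J\Phi,0)$ is $p$-negligible when $2<p<\infty$, and $\frac12\|X^O(t)\|_2^2=(c_\alpha+o(1))\,t^{-1}\ln^2t$.
\end{proposition}

\begin{proof}
We have $\partial_t\Phi=t^{-2}\psi(x/\sqrt t)$ with $\psi$ in the Schwartz class. By Fubini's theorem $\int\partial_t\Phi=-\frac12\int\partial_t|U|^2=\|\rot U\|_2^2=M/t$, where $M=\alpha^2/8\pi$. Thus
\[
\widehat{\partial_s\Phi}=s^{-1}\widehat\psi(\sqrt s\,\xi),\qquad\widehat\Phi(t)=-\int_t^\infty\widehat\psi(\sqrt s\,\xi)\,\frac{ds}s,\qquad\widehat\psi(0)=M.
\]
For $s'\leq\min(s,t)$ one has $e^{-c(t-s')|\xi|^2}|\widehat\psi(\sqrt s\,\xi)|\les(1+t|\xi|^2)^{-1}(1+s|\xi|^2)^{-1}$. Integrating against $ds/s$ in each term of~\eqref{XO} yields~\eqref{XObound}.

Negligibility follows from the second bound of Proposition~\ref{disp}. Use it with $q>1$ close to one for $\Phi(t_0)$, and with $q=1$ for $\partial_s\Phi$, whose $L^1$ norm is $\mathcal O(1/s)$.

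Now let $\xi=\xi'/\sqrt t$ with $\xi'\neq0$ fixed, and $V=\widehat{S_\pl}(t-t_0,\xi)(1,0)$. In Fourier variables, the first term of~\eqref{XO} is $\mathcal O(1)$ and the second contributes $MV\ln t+\mathcal O(1)$. Split the integral at $s=\sqrt t$. For $s\leq\sqrt t$ the integrand is $MV/s+\mathcal O(t^{-1/2})$, so this part contributes $-\frac12MV\ln t+\mathcal O(1)$. On $[\sqrt t,t]$ the function $s^{-1}\widehat\psi(\sqrt s\,\xi)$ has supremum and variation $\mathcal O(t^{-1/2})$. The inverse of the matrix of $\mathcal A$ is $\mathcal O(\sqrt t)$, so an integration by parts shows that this part is $\mathcal O(1)$.

By~\eqref{symbol}, $|V|\to e^{-\kappa|\xi'|^2/2}$. Dominated convergence, justified by~\eqref{XObound}, gives
\[
\frac{t}{\ln^2t}\,\|X^O(t)\|_2^2\ \longrightarrow\ \frac1{4\pi^2}\,\frac{M^2}4\,\frac\pi\kappa=2c_\alpha.
\]
\end{proof}

\subsection{Divergence-free part}

The linearisation of the constant-density equations at the vortex involves
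\[
\B y(t)=-\int_0^te^{(t-s)\triangle}\PP\dv(U\otimes y+y\otimes U)(s)\,ds.
\]
Functions defined for $t\geq t_0$ are extended by zero. Recall that the kernel of $\nabla^je^{t\triangle}\PP\dv$ is $\mathcal O((\sqrt t+|x|)^{-3-j})$.

We use the following result of Gallay and Wayne~\cite{GW}, stated in~\cite[Proposition~2.4]{GM2}. Let $k>3$ and $\|\omega(t)\|_{(k)}=\sqrt t\,\|(1+|x|/\sqrt t)^k\omega(t)\|_2$. For any $\alpha$, solutions of
\begin{equation}\label{linvort}
\partial_t\omega+U\cdot\nabla\omega+(K_{BS}\star\omega)\cdot\nabla\rot U=\triangle\omega
\end{equation}
whose moments of order zero and one vanish satisfy
\begin{equation}\label{gap}
\|\omega(t)\|_{(k)}\les\frac st\,\|\omega(s)\|_{(k)},\qquad0<s\leq t.
\end{equation}
In this subsection $\theta=2/3$.

\begin{proposition}\label{liouville}
If $y=\B y$ on $(0,1]$ and $\|y(t)\|_2\les t^{-\theta}$, then $y=0$.
\end{proposition}

\begin{proof}
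We show that $\omega=\rot y$, which solves~\eqref{linvort}, is localised enough for~\eqref{gap}. By parabolic smoothing and scaling, $\tilde y=|y|+\sqrt t\,|\nabla y|$ satisfies $\|\tilde y(t)\|_2\les t^{-\theta}$. Putting the derivative on the kernel for $s<t/2$ and on the source for $s>t/2$, we get
\[
\tilde y(t)\les\int_0^t\mathcal K_{t-s}\star\frac{\tilde y(s)}{\sqrt s+|\cdot|}\,ds,\qquad\mathcal K_t=(\sqrt t+|x|)^{-3}.
\]
The same integral with $\mathcal K_t=t^{-3/2}e^{-|x|^2/8t}$ bounds $\sqrt t\,|\omega(t)|$. For $k\geq1$, Young's inequality bounds the $L^2$ norm of $|x|^k$ times this integral by
\[
C\int_0^t\Big(\|\mathcal K_{t-s}\|_1\,\||x|^{k-1}\tilde y(s)\|_2+\||x|^k\mathcal K_{t-s}\|_{3/2}\ s^{-\frac16-\theta}\Big)ds.
\]
So a bound $\||x|^{k-1}\tilde y\|_2\les t^{(k-1)/2-\theta}$ makes this quantity $\mathcal O(t^{k/2-\theta})$, provided $k<5/3$ for the first kernel. Take $k=1$, then $k=3/2$ after interpolation, and finally $k=5/2$ with the Gaussian kernel. This gives
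\[
\||x|\,y\|_2\les t^{\frac12-\theta},\qquad\||x|^{5/2}\omega\|_2\les t^{\frac34-\theta}.
\]
The weight $\varphi=\min(|x|,R)^{7/2}$ is radial, so $U\cdot\nabla\varphi=0$ and~\eqref{linvort} yields
\begin{align*}
\tfrac12\tfrac d{dt}\|\varphi\omega\|_2^2&\leq\|\omega\nabla\varphi\|_2^2+\|\varphi\omega\|_2\,\|\varphi\,y\cdot\nabla\rot U\|_2\\
&\les t^{\frac32-2\theta}+t^{\frac14-\theta}\|\varphi\omega\|_2,
\end{align*}
uniformly in $R$. Moreover $\|\varphi\omega(t)\|_2\les Rt^{3/4-\theta}\to0$ as $t\to0$. Hence $\|\varphi\omega\|_2\les t^{5/4-\theta}$, and letting $R\to\infty$ gives $\|\omega(t)\|_{(7/2)}\les t^{-\theta}$.

Finally $\|U\otimes y\|_1\les s^{-\theta}$ is integrable in time, so $\widehat\omega=\mathcal O(|\xi|^2)$ and the moments vanish. Letting $s\to0$ in~\eqref{gap} gives $\omega=0$.
\end{proof}

\begin{corollary}\label{lincor}
Let $y$ be locally bounded on $[t_0,\infty)$ with values in $L^2$. If $y=f+J\B y$ and $\|f(t)\|_2=o(t^{-1/2})$, then $\|y(t)\|_2=o(t^{-1/2})$.
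\end{corollary}

\begin{proof}
Let $y^*(t)=\sup_{s\leq t}(s/t)^\theta\|y(s)\|_2$ and define $f^*$ likewise, so that $f^*=o(t^{-1/2})$. It suffices to find $A$ with $\|y(t)\|_2\leq\frac12y^*(t)+Af^*(t)$ for $t\geq A$, since then $y^*\leq Ct^{-\theta}+2Af^*$.

Suppose this fails for $A=k$ at a time $T_k\geq k$. Set
\[
y_k(t,x)=\sqrt{T_k}\ y(T_kt,\sqrt{T_k}\,x)\,/\,y^*(T_k).
\]
Then $\|y_k(1)\|_2\geq\frac12$ and, on $(0,1]$, $\|y_k\|_2\leq t^{-\theta}$ and $\|y_k-J_{\sqrt{T_k}}\B y_k\|_2\leq t^{-\theta}/k$. By Proposition~\ref{liouville}, $y_k$ tends weakly to zero.

Since $\|U\otimes y_k\|_{4/3}\les s^{-1/4-\theta}$, for each $t$ the sequence $\B y_k(t)$ is bounded in $H^{1/4}$ and tends weakly to zero. So $y_k(t)\to0$ in $L^2_{loc}$, and $U\otimes y_k(t)\to0$ in $L^{4/3}$. By dominated convergence $\|\B y_k(1)\|_2\to0$, a contradiction.
\end{proof}

\section{Energy estimates}

In this section constants depend only on $P,\kappa,\alpha,\sigma$ and on an upper bound $E_0$ for $E(t_0)$. They do not depend on $t_0$ or on the interval of existence.

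\subsection{Logarithmic bound}

We have $\Pi\approx a^2$ where $|a|\leq\frac12$, and $\Pi\approx1+\rho^\gamma$ elsewhere. With $r=2\gamma/(\gamma+1)\in(1,2)$, it follows that
\begin{equation}\label{point}
\zeta:=|a|+\rho|w|+|n|\les\e^{1/2}+\e^{1/r}\les\e^{1/2}+\e,\qquad|P(\rho)-a|\les\e.
\end{equation}
The set $\{\rho<\frac12\}$ has measure $\mathcal O(E)$, and outside it $|w|^2+|aw|\les\e$. Ladyzhenskaya's inequality gives $\|w\|_2^2\les E+\sqrt{ED}\,\|w\|_2$. Therefore
\begin{equation}\label{wL2}
\|w\|_2^2\les E(1+D),\qquad\|aw\|_1\les E\sqrt{1+D}.
\end{equation}
In particular
\[
\int_{\rho<1/2}|\triangle U||w|\les\min(t^{-3/2}\sqrt E,\,t^{-1})\,\|w\|_2\les t^{-3/2}E+t^{-1}\sqrt{ED},
\]
so that
\begin{equation}\label{Rbound}
\mathcal R\leq\frac D2+\frac{CE}t+\int\rho w\cdot\nabla\Phi,\qquad\Big|\int\rho w\cdot\nabla\Phi\Big|\les\frac{1+E}t\ .
\end{equation}
The first estimate below adapts the logarithmic estimate of Gallay and Maekawa~\cite{GM}.

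\begin{proposition}\label{energy}
Every weak solution satisfies
\begin{equation}\label{log}
E(t)+\int_{t_0}^tD\les\ln2t.
\end{equation}
Moreover, if $s$ is admissible and $s\leq t\leq4s$, then
\begin{gather}
E(t)+\frac12\int_s^tD\leq E(s)+s^{-2}+\frac Cs\int_s^tE+C\Big(\frac1s\sup_{[s,t]}E\Big)^{1/2},\label{fine}\\
E(t)+\int_s^tD\les E(s)+\frac1s\ .\label{mono}
\end{gather}
\end{proposition}

\begin{proof}
Fix $T\geq t_0$ and let $V(t)=U(t+T)$. Define $E_V,D_V,\mathcal R_V$ with $V$ in place of $U$. The field $U-V$ is divergence-free and in the Schwartz class, and
\[
E_V-E=\int m\cdot(U-V)+\tfrac12\rho\,(|V|^2-|U|^2).
\]
Test the momentum equation with $U-V$ and the mass equation with $\frac12(|V|^2-|U|^2)$. This shows that $(E_V-E)'=(\mathcal R_V-D_V)-(\mathcal R-D)$, so~\eqref{EI} also holds for $V$. By~\eqref{Rbound} and Gronwall's lemma,
\[
E_V(T)+\int_{t_0}^TD_V\les1+E_V(t_0).
\]
On $[t_0,T]$ we have $\|U-V\|_2^2\les\ln2T$ and $\|U-V\|_\infty\les1$. Also $\rho\leq2+C\e$ and $\int_{t_0}^T\|\nabla(U-V)\|_2^2\les\ln2T$. Thus $E$ and $E_V$ bound each other up to constant factors and $C\ln2T$, and so do the integrals of $D$ and $D_V$. This proves~\eqref{log}.

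Since $U\cdot\nabla\Phi=0$, the mass equation gives
\[
\int_s^t\!\!\int\rho w\cdot\nabla\Phi=\Big[\int a\Phi\Big]_s^t-\int_s^t\!\!\int a\,\partial_t\Phi.
\]
By~\eqref{point} and~\eqref{log} this is bounded by the last term of~\eqref{fine}. Then~\eqref{fine} follows from~\eqref{Rbound}, and~\eqref{mono} from Gronwall's lemma and Young's inequality.
\end{proof}

\subsection{High frequencies}

Write $\Av f=\frac2t\int_{t/2}^tf$, and
\[
\bar E(t)=\sup_{[t/2,t]}E,\qquad\bar D(t)=\frac1t+\int_{t/2}^tD.
\]
The next proposition shows that the energy density is determined by the low frequencies of $X$. Since $D$ does not involve the density, we use a frequency-truncated version of the pressure multiplier of Lions and Feireisl~\cite{L,F}; compare~\cite{FZZ,PS}.

\begin{proposition}\label{HF}
There is $\eta>0$ such that, for $t\geq16t_0$, $t^{-1/4}\leq R\leq t^{1/4}$ and $\Lambda=R/\sqrt t$,
\begin{gather}
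\Av\big\|\e-\tfrac12|J_\Lambda X|^2\big\|_1\les R^{-1/2}\bar E^{3/4}\bar D^{1/4}+t^{-\eta}\bar E,\label{HF1}\\
\Av\|w-J_\Lambda n\|_2^2\les R^{-2}\bar D+t^{-\eta}\bar E,\qquad\Av\|a|w|^2\|_1\les t^{-\eta}\bar E.\label{HF2}
\end{gather}
\end{proposition}

\begin{proof}
The exponent $\eta$ may decrease from line to line. Let $\epsilon=t^{-1/2}+D^{\eta_0}+D^{1/2}$ with $\eta_0=\min(\frac14,\frac1{2\gamma})$. By~\eqref{log},
\[
\Av(\epsilon+\epsilon^2)+\Lambda\bar E^{1/2}\les t^{-\eta}.
\]
In particular $\|J_\Lambda X\|_2\les\sqrt E+\Lambda E\les\sqrt E$ and $\Av\|w\|_2^2\les\bar E$. Let $r'$ be the exponent conjugate to $r$. From~\eqref{point}, \eqref{wL2} and the Gagliardo-Nirenberg inequality,
\begin{equation}\label{dual}
\int\zeta|f|\les E^{\frac12}\|f\|_2+E^{\frac1r}\|f\|_{r'},\qquad\|w\|_p\les E^{\frac1p}\epsilon,
\end{equation}
the latter for $\min(4,r')\leq p<\infty$.

\step1 Taking $f=|w|^2$ gives the second bound of~\eqref{HF2}. For the first, write $w-J_\Lambda n=(1-J_\Lambda)w-J_\Lambda(au)$ and use
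\begin{equation}\label{au}
\|(1-J_\Lambda)w\|_2^2\les\Lambda^{-2}D,\qquad\|J_\Lambda(au)\|_2^2\les E/t+\Lambda^2E^2(1+D).
\end{equation}

\step2 Choose a non-decreasing $C^1$ function $b\leq P$ that equals $P$ on $[0,2]$ and is constant on $[3,\infty)$. We write $b$ for $b(\rho)$. Then $|b|\les\min(1,\sqrt\e)$, and
\[
\partial_tb=-\dv w-\dv(bu)+b_1\dv w,\qquad b_1=1+b-\rho b',\qquad|b_1|\les|b|.
\]
Let $\phi=\nabla(\Lambda^2-\triangle)^{-1}b$. For $2\leq p<\infty$, Calder\'on-Zygmund bounds and~\eqref{dual} give
\[
\|b\|_p+\Lambda\|\phi\|_p+\|\nabla\phi\|_p\les E^{\frac1p},\qquad\big\|(|U|+|w|)(|b|+|\nabla\phi|)\big\|_p\les E^{\frac1p}\epsilon.
\]
Consequently
\[
\|\partial_t\phi\|_2\les\Lambda^{-1}\sqrt D+\sqrt E\,\epsilon,\qquad\|\partial_t\phi\|_{r'}\les E^{1/r'}\epsilon.
\]
In the last bound, the contribution of $b_1\dv w$ is $\mathcal O(\|b_1\|_{r'}\sqrt D)$ by the Hardy-Littlewood-Sobolev inequality.

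We have $-\dv\phi=b-\mathcal Mb$, where $\mathcal M=\Lambda^2(\Lambda^2-\triangle)^{-1}$, and this function is bounded. These bounds allow us, after mollification and cut-off, to test the equation for $n$ with $\phi$. With $\Sigma=\rho u\otimes u-U\otimes U$,
\[
\int P\,(b-\mathcal Mb)=-\frac d{dt}\int n\cdot\phi+\int\big(n\cdot\partial_t\phi+\Sigma:\nabla\phi+\nabla\Phi\cdot\phi\big)+\langle Lw,\phi\rangle.
\]
Here $|\int n\cdot\phi|\les E/\Lambda$. Since $|\Sigma|\les\zeta(|U|+|w|)$, \eqref{dual} bounds the other terms on the right by $C\Lambda^{-1}\sqrt E(\sqrt D+1/t)+CE\epsilon$. The left side equals
\[
\langle b,(1-\mathcal M)b\rangle+\int(P-b)\,b-\int(P-b)\,\mathcal Mb.
\]
Its last term is $\mathcal O(\Lambda E^{3/2})$, because $0\leq P-b\les\e$ and $\|\mathcal Mb\|_\infty\les\Lambda\sqrt E$. Since $b\geq P(2)$ on the support of $P-b$, the first two terms control
\[
W=\|(1-J_\Lambda)b\|_2^2+\|P-b\|_1.
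\]
Averaging in time and using $t\Lambda\geq t^{1/4}$, we obtain
\begin{equation}\label{W}
\Av W\les R^{-1}(\bar E\bar D)^{1/2}+t^{-\eta}\bar E.
\end{equation}

\step3 Pointwise, $|\Pi-b^2/2|\les|b|^3+(P-b)$ and $|b-a|\les\e$. Splitting one factor $b$ into $J_\Lambda b$ and $(1-J_\Lambda)b$ gives $\|b\|_3^3\les\Lambda E^{3/2}+\sqrt{EW}$. Also $\|b-J_\Lambda a\|_2\les\sqrt W+\Lambda E$ and $W\les E$. Hence
\[
\|\Pi-\tfrac12(J_\Lambda a)^2\|_1\les\sqrt{EW}+\Lambda E^{3/2}.
\]
On the other hand, \eqref{HF2} gives
\[
\Av\big\|\rho|w|^2-|J_\Lambda n|^2\big\|_1\les R^{-1}(\bar E\bar D)^{1/2}+t^{-\eta}\bar E.
\]
With~\eqref{W}, this proves~\eqref{HF1} when $\bar D\leq R^2\bar E$. Otherwise~\eqref{HF1} is trivial, its left side being $\mathcal O(\bar E)$.
\end{proof}

\subsection{Low frequencies}

Since $n=w+au$, system~\eqref{CNS} reads $\partial_tX=\mathcal AX+(0,\nabla\Phi-\dv\Theta-L(au))$, with
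\begin{equation}\label{Theta}
\Theta=U\otimes n+n\otimes U+\rho w\otimes w-aU\otimes U+(P(\rho)-a)\,\mathbf I.
\end{equation}
Thus $JX=X^L+X^O+X^{NL}$, where $X^L(t)=S(t-t_0)JX_0$ and
\[
X^{NL}(t)=-\int_{t_0}^tS(t-s)J\big(0,\ \dv\Theta+L(au)\big)\,ds.
\]
By~\eqref{point}, $|\Theta|\les\e+|U|\sqrt\e$ and $|au|\les|aw|+\e+|U|\sqrt\e$. So each of $\Theta$ and $au$ is a sum $F_1+F_2$ with
\begin{equation}\label{source}
\|F_1(s)\|_1\les E(1+D),\qquad\|F_2(s)\|_q\les s^{\frac1q-1}\sqrt E,\quad1<q\leq2.
\end{equation}
Introduce
\[
Z(t)=\sup_{t_0\leq s\leq t}(s/t)^\sigma E(s).
\]
Let $t_0\leq t\leq T$ and $\Lambda=R/\sqrt T\leq\frac12$. Proposition~\ref{disp}, \eqref{source} with $q=2$, and~\eqref{log} give
\begin{equation}\label{LF}
\|J_\Lambda X^{NL}(t)\|_2\les R^2Z(T)\Big(\frac tT\Big)^{1-\sigma}+R\sqrt{Z(T)}\Big(\frac tT\Big)^{\frac{1-\sigma}2}+\frac{R^2\ln^22T}T.
\end{equation}
Moreover $\|J_\Lambda X^L(t)\|_2^2\les(1+R^2)\,g(T)$.

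\subsection{Existence}

The following result is not used in the proofs of the theorems.

\begin{proposition}\label{existence}
Let $P=(\rho^\gamma-1)/\gamma$ with $\gamma>1$, and $\lambda+\mu\geq0$. Every datum with $E(t_0)<\infty$ generates a global weak solution.
\end{proposition}

\begin{proof}
We use three facts from the Lions-Feireisl theory~\cite{L,FNP,F}. First, on a disc with no-slip conditions, finite-energy data generate renormalised solutions that satisfy the energy inequality from the initial time. Second, a sequence of such solutions with locally bounded energy and dissipation, and locally strongly convergent data, has a subsequence converging to a renormalised solution. Along it, $(\rho,m)$ converges in distributions at each time and $\rho u\otimes u$ converges in space-time distributions. Third, renormalised densities are continuous in time with values in $L^1_{loc}$, up to the endpoints.

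\step1 Let $U_k=\chi(x/k)U$, which is divergence-free. Solve~\eqref{CNS} on the disc of radius $3k$ with datum $(\rho_0,\,m_0+\rho_0(U_k-U)(t_0))$, and extend the solution by $(1,0)$. The change of reference made in Proposition~\ref{energy} gives, for the energy relative to $U_k$,
\[
E_k(t)+\int_{t_0}^tD_k\leq E(t_0)+\int_{t_0}^t\!\!\int(\triangle U_k-\rho\,\partial_tU_k-\rho u\cdot\nabla U_k)\cdot(u-U_k).
\]
On bounded time intervals $U_k$ obeys the pointwise bounds of $U$, and $\triangle U_k-\partial_tU_k\to0$ in $L^2$. The proof of~\eqref{Rbound} and Gronwall's lemma therefore give uniform bounds. The coefficients on the right have uniformly small tails in $L^2\cap L^\infty$, so the right side passes to the limit. We obtain a solution on the plane for which
\[
\mathcal F(t)=E(t)+\int_{t_0}^t(D-\mathcal R)
\]
satisfies $\mathcal F(t)\leq\mathcal F(t_0)$ for all $t$.

\step2 To obtain~\eqref{EI} from later times we use a restarting argument of Feireisl, J\"ungel and Luk\'a\v cov\'a-Medvid'ov\'a~\cite{FJL}. Consider a solution on $[t_0,t_1]$, possibly with $t_1=t_0$, such that $\mathcal F(t)\leq\mathcal F(s)+s^{-2}$ for all $s\leq t$. Continue it by Step~1 from its value at $t_1$, so that $\mathcal F(t)\leq\mathcal F(t_1)$ for $t\geq t_1$. Since $\mathcal F$ is lower semicontinuous, $\mathcal F(t_1)\leq\mathcal F(s)+s^{-2}$ for $s$ near $t_1$. So the property persists on a longer interval.

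An increasing union of such solutions on a bounded interval has bounded energy and dissipation. It extends to the endpoint by weak continuity, and keeps the property by lower semicontinuity. Zorn's lemma then provides a global solution.
\end{proof}

\section{Non-linear terms}

\subsection{Constant-density limit flows}

We shall use~\cite[Proposition~1.3]{GW}. It states that a solution $\omega\in C((0,T);L^1\cap L^\infty)$ of the constant-density vorticity equation which is bounded in $L^1$, and tends weakly to $\alpha\delta_0$ as $t\to0$, is equal to $\rot U$.

\begin{proposition}\label{rigid}
Let $v\in C((0,1];L^2)\cap L^2_{loc}((0,1];H^1)$ satisfy
\begin{equation}\label{limit}
v(t)=\B v(t)-\delta\int_0^te^{(t-s)\triangle}\PP\dv(v\otimes v)\,ds
\end{equation}
with $\delta=1$. Assume that there are $K$ and positive times $s_j\to0$ such that $\|v(t)\|_2^2\leq K(s_j/t)^\sigma$ for $0<t\leq s_j$. Then $v=0$.
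\end{proposition}

\begin{proof}
We claim that $\|\nabla v(t_j)\|_1\leq C$ for some $t_j\in[s_j/2,s_j]$, with $C$ independent of $j$. By scaling we may take $s_j=1$. Let $\Sigma=U\otimes v+v\otimes U+v\otimes v$. The kernel of $e^{t\triangle}\PP\dv$ has norm $Ct^{-1/2}$ in $L^1$ and $Ct^{-3/4}$ in $L^{4/3}$. Hence
\[
\|v(t)\|_{4/3}\les\int_0^t\big((t-s)^{-\frac12}s^{-\frac14-\frac\sigma2}+(t-s)^{-\frac34}s^{-\sigma}\big)ds\les t^{\frac14-\sigma}.
\]
Since $\|U\|_4\les s^{-1/4}$, we get $\|\Sigma(s)\|_1\les s^{-\sigma}$.

The energy identity bounds $\nabla v$ in $L^2(\frac18,1;L^2)$, so $\nabla\Sigma$ is bounded in $L^2(\frac18,1;L^1+L^{4/3})$. Differentiate~\eqref{limit}, with the derivative on the kernel for $s<\frac18$ and on $\Sigma$ for $s>\frac18$. Young's inequality bounds $\nabla v$ in $L^2(\frac14,1;L^{4/3})$. Now $\nabla\Sigma$ is bounded in $L^2(\frac14,1;L^1)$, and the same argument bounds $\nabla v$ in $L^2(\frac12,1;L^1)$. The claim follows.

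The field $U+v$ is a smooth constant-density flow for $t>0$. Its vorticity solves an advection-diffusion equation, so its $L^1$ norm does not increase after $t_j$. As $t_j\to0$, this norm is bounded on $(0,1]$. Finally $v(t)\to0$ in distributions as $t\to0$, because $\Sigma$ is integrable. The result quoted above gives $v=0$.
\end{proof}

\subsection{Rescaled sequences}

\begin{proposition}\label{compact}
Consider weak solutions on intervals $[t_{0,k},T_k]$, with the same $\alpha$ and initial energies at most $E_0$, and numbers $0<\delta_k\leq1$. Assume
\[
T_k/t_{0,k}\to\infty,\qquad Z_k(T_k)\leq K\delta_k^2,\qquad g_k(T_k)=o(\delta_k^2),
\]
and one of the following conditions:
\begin{enumerate}
\item[(a)] $\delta_k\to0$;
\item[(b)] $\delta_k=1$ and, for each $0<\tau<\frac12$ and all large $k$, there is $s\in[\tau^2,\tau]$ with $Z_k(sT_k)\leq K$.
\end{enumerate}
Then $\delta_k^{-2}E_k(tT_k)\to0$, locally uniformly for $t\in(0,1]$.
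\end{proposition}

\begin{proof}
Let $\delta=\lim\delta_k$, and note that $T_k^{-\sigma}=o(\delta_k^2)$. Evaluating the $k$-th solution at $(T_kt,\sqrt{T_k}\,x)$, define
\[
(X_k,w_k)=\frac{\sqrt{T_k}}{\delta_k}\,(X,w),\qquad\Theta_k=\frac{T_k}{\delta_k}\,\Theta,\qquad\e_k=\frac{T_k}{\delta_k^2}\,\e.
\]
We write $X_k=(a_k,n_k)$ and extend these functions by zero to $(0,1]$. Then
\[
\|\e_k(t)\|_1\leq Kt^{-\sigma},\qquad|\Theta_k|\les\e_k+|U|\sqrt{\e_k}.
\]
For each fixed integer $R\geq1$ and large $k$, $\|J_RX_k(t)\|_2^2\les\|\e_k(t)\|_1$. By~\eqref{mono} and~\eqref{wL2}, $w_k$ is bounded in $L^2(\tau,1;H^1)$ for each $\tau>0$. Proposition~\ref{HF} gives
\begin{equation}\label{HFk}
\limsup_k\int_\tau^1\Big(\big\|\e_k-\tfrac12|J_RX_k|^2\big\|_1+\|w_k-J_Rn_k\|_2^2\Big)dt\leq C_\tau R^{-1/2}.
\end{equation}
For fixed $t$ and $R$, the contributions of $X^L$ and $X^O$ to $J_RX_k(t)$ tend to zero in $L^2$, hence in $L^4$.

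\step1 \emph{The curl-free part tends to zero in $L^4$.} Apply the second bound of Proposition~\ref{disp} with $p=4$, taking $q=1$ for $F_1$ and $q=4/3$ for $F_2$. The contribution of $X^{NL}$ to $\|J_RX_{k,\pl}(t)\|_4$ is at most
\[
C_R\,T_k^{-\frac18}\int_0^t(t-s)^{-\frac14}\big(s^{-\sigma}+s^{-\frac14-\frac\sigma2}\big)ds+C_R\frac{\ln^2T_k}{\delta_kT_k},
\]
where the last term comes from $\int ED$. This tends to zero.

\step2 \emph{The divergence-free part tends to zero in $L^4$.} Since it is bounded in $L^2$, it suffices to show that $J_R\PP n_k(t,x_k)\to0$ for every sequence $x_k$. After extraction, either $x_k$ is bounded or $|x_k|\to\infty$. In the second case we translate all functions by $x_k$. Then $U$ tends to zero locally uniformly, and the argument below applies with $\alpha=0$ in the limit.

We have $\partial_tJ_R\PP n_k=J_R\PP(\triangle w_k-\dv\Theta_k)$, which is bounded in $L^2(\tau,1;L^2)$. By Ascoli's theorem we may assume that $J_R\PP n_k$ converges locally uniformly on $(0,1]\times\R^2$, for every $R$. By Step~1 and~\eqref{HFk}, $w_k$ then converges strongly in $L^2_{loc}$ to a divergence-free field $v\in L^2_{loc}((0,1];H^1)$. The limit of $J_R\PP n_k$ is $J_Rv$, and for almost every $t$
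\begin{equation}\label{lsc}
\|v(t)\|_2^2\les\liminf_k\|\e_k(t)\|_1\leq Kt^{-\sigma}.
\end{equation}

By~\eqref{source}, $n_k-w_k\to0$ in $L^1_{loc}$. By~\eqref{HF2}, the factor $\rho$ in $\rho w\otimes w$ may be replaced by one in the limit. The term $aU\otimes U$ gains a factor $T_k^{-1/2}$ under rescaling. Testing with divergence-free fields, we find
\[
\partial_tv-\triangle v+\PP\dv(U\otimes v+v\otimes U+\delta\,v\otimes v)=0.
\]
As usual in two dimensions, $v\in C((0,1];L^2)$. By~\eqref{LF}, $\|J_Rv(t)\|_2\leq C_Rt^{(1-\sigma)/2}$. So Duhamel's formula for $J_Rv$ may be started at time zero, and $v$ satisfies~\eqref{limit}.

In case (a), $v=0$ by Proposition~\ref{liouville}. In case (b), extract so that the times associated with $\tau=2^{-j}$ converge to some $s_j\in[4^{-j},2^{-j}]$, for every $j\geq2$. By~\eqref{lsc}, $\|v(t)\|_2^2\les K(s_j/t)^\sigma$ for $t\leq s_j$. Then $v=0$ by Proposition~\ref{rigid}.

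\step3 \emph{The energy tends to zero.} Let $f_k=|J_RX_k|$ and $r_k=|\e_k-\frac12f_k^2|^{1/2}$. Then $\sqrt{\e_k}\leq f_k+r_k$, so
\[
\|\Theta_k\|_{L^1+L^2}\les\|f_k\|_4^2+\|U\|_4\|f_k\|_4+\|r_k\|_2^2+\|U\|_\infty\|r_k\|_2.
\]
Integrate over $(\tau,1)$, let $k\to\infty$ using Steps~1 and~2, and then let $R\to\infty$ using~\eqref{HFk}. Since also $\|\Theta_k\|_{L^1+L^2}\les s^{-(1+\sigma)/2}$, we get $\int_0^1\|\Theta_k\|_{L^1+L^2}\to0$.

The contribution of $L(au)$ obeys~\eqref{LF} with an extra factor $R/\sqrt{T_k}$. Duhamel's formula therefore gives $\|J_RX_k(t)\|_2\to0$ for all $t$ and $R$. By~\eqref{HFk} again, $\int_\tau^1\|\e_k\|_1\to0$ for every $\tau>0$. Inequality~\eqref{mono} turns this into locally uniform convergence.
\end{proof}

\subsection{Finite-energy data}

We prove the first part of Theorem~\ref{main}.

\step1 \emph{Local stability.} We claim that there are $\varepsilon_1,A>0$ such that every weak solution with $E(t_0)\leq E_0$ satisfies
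\begin{equation}\label{contract}
Z(t)\leq\varepsilon_1\quad\Longrightarrow\quad E(t)\leq\tfrac12Z(t)+Ag(t).
\end{equation}
Otherwise there are solutions and times $T_k$ with $\delta_k^2=Z_k(T_k)\to0$ and $E_k(T_k)>\frac12\delta_k^2+kg_k(T_k)$. Then $g_k(T_k)=o(\delta_k^2)$. If $T_k/t_{0,k}$ were bounded along a subsequence, iterating~\eqref{mono} would give $E_k(T_k)\les g_k(T_k)$, which is excluded. So case (a) of Proposition~\ref{compact} applies and gives $E_k(T_k)=o(\delta_k^2)$, a contradiction.

The functions $t^\sigma Z$ and $t^\sigma g$ are non-decreasing. As long as $Z\leq\varepsilon_1$ on $[t_1,t]$, \eqref{contract} therefore implies
\begin{equation}\label{stable}
Z(t)\leq\max\big((t_1/t)^\sigma Z(t_1),\ 2Ag(t)\big).
\end{equation}
By~\eqref{mono}, $Z\les Z(t)+g(t)$ on $[t,2t]$. By induction over dyadic intervals, \eqref{stable} holds for all $t\geq t_1$ as soon as $Z(t_1)+\sup_{t\geq t_1}g$ is small enough.

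Take $t_1=t_0$ and $E_0=1$. Since $g\les E(t_0)+t_0^{-\sigma}$, this proves the stability statement, also for solutions defined on a bounded interval. For a general global solution it remains to show that $\liminf Z=0$. From now on constants may depend on the solution.

\step2 \emph{The dissipation controls the energy.} We use Fourier splitting in the spirit of Schonbek~\cite{S}, with a radius that depends on the energy. Take $R^4=\vartheta/(1+Z(t))$, where $0<\vartheta<1$. By~\eqref{log} this is allowed in Proposition~\ref{HF} for large $t$. By~\eqref{LF} and~\eqref{XObound}, $\|J_\Lambda X\|_2^2\les1+\sqrt\vartheta\,Z(t)$ on $[t/2,t]$. So~\eqref{mono} and~\eqref{HF1} give
\[
E(t)\les\Av E+\frac1t\les1+\sqrt\vartheta\,Z(t)+\vartheta^{-1/8}(1+Z(t))^{7/8}\bar D(t)^{1/4}.
\]
For $\vartheta$ small, Young's inequality yields $E(t)\leq\frac12Z(t)+C(1+\bar D(t)^2)$. Taking the weighted supremum, we obtain
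\begin{equation}\label{ZD}
Z(t)\les(1+\DD(t))^2,\qquad\DD(t)=\int_{t_0}^t(s/t)^{\sigma/2}D(s)\,ds.
\end{equation}

\step3 \emph{Choice of times.} By~\eqref{log}, the continuous function $\int_{t_0}^tD-K\ln t$ tends to $-\infty$ if $K$ is large. Choose $T_k\to\infty$ at which it attains its minimum over $[t_0,T_k]$. Then
\[
\int_s^{T_k}D\leq K\ln(T_k/s),\qquad t_0\leq s\leq T_k.
\]
A dyadic decomposition gives $\DD(\tau T_k)\les1+|\ln\tau|$ for $\tau\leq1$. Since $t\DD'=tD-\frac\sigma2\DD$, for $\tau<\frac12$ and large $k$ we have
\[
\frac\sigma2\int_{\tau^2T_k}^{\tau T_k}\DD\,\frac{dt}t\leq\DD(\tau^2T_k)+\int_{\tau^2T_k}^{T_k}D\les|\ln\tau|.
\]
So $\DD(sT_k)\leq C$ for some $s\in[\tau^2,\tau]$, with $C$ independent of $\tau$ and $k$.

By~\eqref{ZD}, case (b) of Proposition~\ref{compact} applies. Thus $E(\tau T_k)\to0$ locally uniformly on $(0,1]$. Since also $E(\tau T_k)\les(1+|\ln\tau|)^2$, we get $Z(T_k)\to0$. Now~\eqref{stable} gives $E=\mathcal O(g)$.\CQFD

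\subsection{Localised data}

We prove the last two parts of Theorem~\ref{main}. For a localised datum $\widehat{X_0}$ is bounded, and $\widehat{\rot n}(t_0,\xi)=\mathrm i\beta\cdot\xi+o(|\xi|)$ as $\xi\to0$. Write $t^{b+}$ for $t^{b+\eta}$ with $\eta>0$ arbitrarily small. The first part, used for all $\sigma<1$, and~\eqref{mono} give
\begin{equation}\label{almost}
E(t)+\int_t^{2t}D\les t^{-1+}.
\end{equation}

Fix $2\leq p<\infty$ and let $\frac1q=\frac12+\frac1{2p}$. By Proposition~\ref{disp}, $\nabla S(t)J$ has norm $\mathcal O((1+t)^{-1})$ from $L^1$ to $L^p$, and $\mathcal O((1+t)^{-1+1/(2p)})$ from $L^q$ to $L^p$. So the sources $F_1$ of~\eqref{source} contribute $\mathcal O(t^{-1+})$ to $\|X^{NL}\|_p$, which is $p$-negligible. The sources $F_2$ contribute at most
\begin{equation}\label{border}
C\int_{t_0}^t(1+t-s)^{-1+\frac1{2p}}\,s^{-1+\frac1{2p}+}\,ds\les t^{-1+\frac1p+}.
\end{equation}
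Any additional fixed negative power of $s$ or of $1+t-s$ makes this $p$-negligible.

\step1 \emph{Curl-free part.} When $p>2$, the second bound of Proposition~\ref{disp} provides such a power for $X^{NL}_\pl$. It also shows that $X^L_\pl=S_\pl(t-t_0)J(\rho_0-1,m_1)$ is $p$-negligible. With Proposition~\ref{sound},
\begin{equation}\label{acoustic}
J\big(X_\pl-(\Phi,0)\big)\ \text{ is $p$-negligible for }2<p<\infty.
\end{equation}

\step2 \emph{Reduction of the source.} Let $v=J\PP n$. We claim that, for $2\leq p<\infty$,
\begin{equation}\label{reduce}
X^{NL}+\int_{t_0}^tS(t-s)J\big(0,\dv(U\otimes v+v\otimes U)\big)ds\ \text{ is $p$-negligible.}
\end{equation}
Insert $n=v+J\QQ n+(1-J)w+(1-J)(au)$ in~\eqref{Theta}. Up to sources of type $F_1$, the terms to be discarded are the following.
\begin{itemize}
\item $L(au)$ has an extra derivative, which gains $(1+t-s)^{-1/2}$ in~\eqref{border}.
\item $aU\otimes U$ and $U\otimes(1-J)(au)$ gain $s^{-1/2}$.
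\item By~\eqref{acoustic} with exponent $3$, $\|U\otimes J\QQ n\|_q\les s^{-1+1/(2p)-\eta}$ for some $\eta>0$.
\item $\|U\otimes(1-J)w\|_q\les s^{-\frac12+\frac1{2p}}\sqrt D\leq s^{-1+\frac1{4p}}+s^{\frac3{4p}}D$. By~\eqref{almost} this contributes $\mathcal O(t^{-1+\frac3{4p}+})$.
\end{itemize}
This proves~\eqref{reduce}.

\step3 \emph{The dipole.} The field $\dv(U\otimes u^\beta+u^\beta\otimes U)=\alpha(\beta\cdot\nabla)(u^G\cdot\nabla u^G)$ is a gradient, and $u^\beta$ solves the heat equation. So $y=v-u^\beta$, considered for $t\geq t_0$, satisfies
\begin{equation}\label{yeq}
y=f_0+f_1+J\B y,\qquad f_0(t)=e^{(t-t_0)\triangle}y(t_0),
\end{equation}
where $f_1$ is $p$-negligible for $2\leq p<\infty$. The function $\widehat y(t_0)$ is bounded and tends to zero at the origin. Hence $\|\nabla^jf_0\|_p=o(t^{-1+1/p-j/2})$ for all $j\geq0$ and $p\geq2$.

Corollary~\ref{lincor} gives $\|y\|_2=o(t^{-1/2})$. Then $\|U\otimes y\|_q=o(s^{-1+1/(2p)})$, and~\eqref{yeq} gives $\|y\|_p=o(t^{-1+1/p})$. With~\eqref{acoustic}, this proves~\eqref{prof1} and its version for $p=2$.

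Finally $\|w-Jn\|_p\les\sqrt D+\|J(au)\|_2$. By~\eqref{au} and~\eqref{almost}, $\Av\|w-Jn\|_p^2\les t^{-2+}$. This yields~\eqref{prof2} and its version for $p=2$.

\step4 \emph{The energy.} We now know that $\|v\|_2\les t^{-1/2}$. Also $\|X^L\|_2\les t^{-1/2}$, since $\widehat{X_0}$ is bounded. So~\eqref{reduce} gives
\begin{equation}\label{L2}
\|JX-X^O\|_2\les t^{-1/2}.
\end{equation}
Let $\Gamma(t)=t^{-1}(1+\alpha^4\ln^2t)$, so that $\|JX\|_2^2\les\Gamma$. For fixed $R\geq1$ and $\Lambda=R/\sqrt t$, \eqref{HF1} and~\eqref{mono} give
\begin{equation}\label{last}
\Av\big|E-\tfrac12\|J_\Lambda X\|_2^2\big|\les(R^{-1/2}+t^{-\eta})\Big(\sup_{[t/4,t]}E+\frac1t\Big).
\end{equation}
Using~\eqref{mono} again, for any $\vartheta>0$ we get $E(t)\leq C\Gamma(t)+\vartheta\sup_{[t/4,t]}E$ for large $t$. Taking $\vartheta$ small and considering the supremum of $E/\Gamma$, we find $E\les\Gamma$. This settles the case $\alpha=0$.

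Let $\alpha\neq0$. By~\eqref{XObound}, $\|(1-J_\Lambda)X^O\|_2^2\les R^{-2}\Gamma$ on $[t/2,t]$. Combine~\eqref{L2}, \eqref{last} and Proposition~\ref{sound}, and let $t\to\infty$ and then $R\to\infty$. We obtain
\[
\Av\big|E(s)-c_\alpha s^{-1}\ln^2s\big|=o(\Gamma(t)).
\]
By~\eqref{fine}, $E(t)\leq E(s)+(C\vartheta+o(1))\Gamma(s)$ when $s$ is admissible and $s\leq t\leq(1+\vartheta)s$. Averaging this in $s$ gives the upper bound in~\eqref{law} as $\vartheta\to0$. Averaging it in $t$ gives the lower bound. Theorem~\ref{main} is proved.\CQFD

\subsection{Smooth data}

We prove Theorem~\ref{smooth} by an energy estimate of Kawashima type~\cite{K}. While $\rho$ is near one, use the unknown $Y=(h,w)$ with $h=\Pi'(\rho)-\Phi$. It solves
\begin{align*}
(\partial_t+u\cdot\nabla)h+P'(\rho)\dv w&=-\partial_t\Phi-w\cdot\nabla\Phi,\\
(\partial_t+u\cdot\nabla)w+\nabla h-\rho^{-1}Lw&=-w\cdot\nabla U+(\rho^{-1}-1)\triangle U.
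\end{align*}
This is a symmetrisable hyperbolic-parabolic system with smooth coefficients and a source in every Sobolev space. The classical local theory gives a unique solution in $H^N$, which continues as long as it stays small in $H^N$. It is a weak solution in the sense of Definition~\ref{def}.

\step1 \emph{Top-order estimate.} Assume that $\|Y\|_{W^{1,\infty}}+1/t$ is small. Set $(h_N,w_N)=\nabla^NY$ and
\[
z=\|\nabla^NY\|_2+t^{-N/2}(\|Y\|_2+t^{-1/2}),\qquad\Xi=\|\nabla Y\|_\infty+\|Y\|_\infty^2+t^{-1}.
\]
By~\eqref{Oseen}, Moser's product and commutator estimates, and interpolation,
\begin{align*}
(\partial_t+u\cdot\nabla)h_N+P'(\rho)\dv w_N&=G_1,\\
(\partial_t+u\cdot\nabla)w_N+\nabla h_N-Lw_N&=G_2+\nabla G_3.
\end{align*}
Here $\|G_1\|_2+\|G_2\|_2\les\Xi z$, and $G_3=\nabla^{N-1}((\rho^{-1}-1)Lw)$ satisfies $\|G_3\|_2\les\|a\|_\infty\|\nabla w_N\|_2+\Xi z$. Define
\begin{align*}
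\mathcal E&=\int P'(\rho)^{-1}|h_N|^2+|w_N|^2+\vartheta\,w_N\cdot\nabla(1-\triangle)^{-1}h_N,\\
\mathcal G&=\|\nabla w_N\|_2^2+\|\nabla(1-\triangle)^{-1/2}h_N\|_2^2.
\end{align*}
The time derivative of the first two terms of $\mathcal E$ is at most $-c\|\nabla w_N\|_2^2+C\Xi z^2$. For the third, write $u\cdot\nabla h_N=\dv(uh_N)-h_N\dv w$ and use $\|u\|_\infty^2\les\Xi$. Its derivative is at most $\vartheta(-\mathcal G+C\|\nabla w_N\|_2\sqrt{\mathcal G}+C\Xi z^2)$. For a small fixed $\vartheta$ we get
\begin{equation}\label{top}
\mathcal E\approx\|\nabla^NY\|_2^2,\qquad\mathcal E'+c\,\mathcal G\leq C\,\Xi z^2.
\end{equation}

Suppose that $\|Y\|_2+t^{-1/2}\leq\delta(t)=\delta_1(t/t_1)^{-\theta}$ for $t\geq t_1$, with $0\leq\theta<\frac12$ and $\delta_1$ small. Let $\ell=(\|\nabla^NY\|_2/\delta)^{1/N}$. The frequencies below $\ell/2$ carry at most a fraction $4^{-N}$ of $\|\nabla^NY\|_2^2$, so $\mathcal G\gtrsim\min(1,\ell^2)\,\mathcal E$. The Gagliardo-Nirenberg inequalities give $\Xi\les\delta\ell^2+1/t$.

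Let $A$ be a large constant and $t_1\geq A$. Whenever $\ell^2\geq A/t$, we have $z^2\les\mathcal E$, and $\Xi$ is a small multiple of $\min(1,\ell^2)$. Then~\eqref{top} gives $\mathcal E'\leq-(N+1)\mathcal E/t$. So $t^N\mathcal E/\delta^2$ decreases whenever it exceeds $CA^N$, and
\begin{equation}\label{topdecay}
\mathcal E(t)\leq t^{-N}\delta(t)^2\max\big(CA^N,\ t_1^N\mathcal E(t_1)/\delta_1^2\big).
\end{equation}

\step2 \emph{Global existence.} Take $t_1=t_0$ and $\theta=0$. As long as $Y$ is small in $H^N$, the stability bound of Section~3.3 allows $\delta_1^2\approx E(t_0)+t_0^{-\sigma}$. Then~\eqref{topdecay} gives $\|Y(t)\|_{H^N}^2\les\|(a,w)(t_0)\|_{H^N}^2+t_0^{-\sigma}$. A continuity argument proves the first part of Theorem~\ref{smooth}.

\step3 \emph{Profiles.} Consider an $H^N$-solution with localised datum. By~\eqref{almost} and interpolation, $\|Y\|_2\les t^{-1/2+}$ and $\|Y\|_{W^{1,\infty}}\to0$. Apply~\eqref{topdecay} with $t_1$ large and $\theta$ near $\frac12$. With Moser's estimates, this gives
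\[
\|\nabla^NX\|_2\les t^{-\frac{N+1}2+}.
\]
The same bound holds for $\Phi$ and $u^\beta$. Let $\Lambda=t^{-1/2+\eta'}$ with $\eta'>0$ small. For $j\leq N-2$ and $2<p\leq\infty$,
\[
\|\nabla^j(1-J_\Lambda)(X_\pl-(\Phi,0))\|_p\les\Lambda^{j+1-\frac2p-N}\,t^{-\frac{N+1}2+}=o(t^{-1+\frac1p-\frac j2}).
\]
The low frequencies obey the same estimate if $\eta'$ is small enough. This follows from Bernstein's inequality and~\eqref{acoustic} with exponent $\min(p,3)$. The second limit of Theorem~\ref{smooth} is proved.

For the first, the part $(1-J)\PP n$ is handled by the same high-frequency bound, so it remains to treat $y$. Set $[f]_k(t)=\sqrt t\,\|(1-t\triangle)^{k/2}f(t)\|_2$. For $k\leq N-\frac12$ and $\eta'$ small, the quantities $[(1-J_\Lambda)y]_k$, $[f_0]_k$ and $[J_\Lambda f_1]_k$ tend to zero. Moreover, by the smoothing of the heat kernel,
\[
[\B y]_{k+\frac12}(t)\les t^{-1/4}\int_{t_0}^{t/2}s^{-3/4}[y]_0(s)\,ds+\sup_{[t/2,t]}[y]_k.
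\]
We know that $[y]_0\to0$. By~\eqref{yeq} and induction in steps of $\frac12$, $[y]_{N-1/2}\to0$. Sobolev's embedding in the variable $x/\sqrt t$ gives $\|\nabla^jy\|_p=o(t^{-1+1/p-j/2})$ for $j\leq N-2$ and $2\leq p\leq\infty$. Theorem~\ref{smooth} is proved.\CQFD

\end{document}
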